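\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Three-dimensional ancient solutions to the Ricci flow have a circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A solution $(M,g(t))$ of $\partial_tg=-2\Ric$ is \emph{ancient} if it is defined for all $t\le0$. In this paper ancient solutions are connected and complete, with curvature bounded on compact time intervals. There are two kinds.
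\begin{itemize}
\item A solution is \emph{noncollapsed} if it is $\kappa$-noncollapsed at all scales for some $\kappa>0$, in the sense of Perelman \cite{P}.
\item Otherwise it is \emph{collapsed}.
\end{itemize}

On surfaces both kinds are understood. Chu \cite{Chu} proved that a non-flat noncompact solution has finite circumference at infinity, and that $R_{\max}(t)=\sup R(\cdot,t)$ stays away from zero as $t\to-\infty$. The first fact removes the width hypothesis from the theorem of Daskalopoulos and Sesum \cite{DS}. Together with \cite{DHS}, this shows that a non-flat simply connected ancient surface is the round sphere, the cigar, or the King--Rosenau solution. All of them are rotationally symmetric.

In dimension three, the simply connected noncollapsed solutions are rotationally symmetric and have been classified \cite{B2,BK,BDS}. Collapsed solutions are much more plentiful. They include the examples of Fateev \cite{Fa} and of Bakas, Kong and Ni \cite{BKN}, Lai's flying wings \cite{L1}, and the pancake of Bourni, Buttsworth, Lafuente and Langford \cite{BBLL}. Each of these is invariant under a circle. Lai \cite{L2} proved that every three-dimensional steady gradient soliton is $O(2)$-symmetric, and suggested that this is the most universal symmetry of ancient solutions. For homogeneous collapsed solutions, see \cite{KPS}.

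Our main result, Theorem \ref{thm:main}, is that \emph{every simply connected three-dimensional ancient solution, compact or not, is invariant under an effective circle action}. We assume no soliton structure, no asymptotic shape, and no bound on width or girth. Along the way we extend the two theorems of Chu to dimension three. A collapsed solution of positive curvature either has diameter $O(\sqrt{|t|})$ along a sequence of times, or has finite circumference and satisfies $\lim_{t\to-\infty}R_{\max}(t)>0$.

The paper is arranged in the following way. Section 2 studies collapsed limits backwards in time, and turns short geodesic loops into vector fields that are Killing to high order. Section 3 treats solutions of small diameter. In Section 4, Theorem \ref{thm:circ} shows that all other collapsed solutions have finite circumference. In Section 5, Theorem \ref{thm:killing} shows that finite circumference forces a circle symmetry. Section 6 contains the main theorem and the bound on $R_{\max}$.

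Several ideas are borrowed. Evolving vector fields by the heat equation, so that their Lie derivatives solve the Lichnerowicz equation, is due to Brendle \cite{B1,B2}. Lai \cite{L2} combined this with the heat kernel attached to the Anderson--Chow estimate \cite{AC}. She also applied Perelman's curvature estimate on local covers to bound the circles of a steady soliton. The calculus of short loops is Gromov's \cite{BuK}, and approximating a map near the identity by a flow is classical in averaging theory \cite{Ne}.

\section{Limits backwards in time}

In this section we collect estimates that need no lower volume bound, and we describe the collapsed limits.

Let $M^3$ be simply connected. The curvature operator is nonnegative \cite{Ch}. If some sectional curvature vanishes, the solution is the product of a line and an ancient surface \cite{H1}, and is therefore symmetric. \emph{Until Section 6 we assume that the sectional curvature is positive.} Thus $M$ is $\mathbb S^3$ or $\R^3$, and contains no Klein bottle. We have $0<\Ric\le\frac R2g$. By the Harnack estimate \cite{H2}, $R$ is nondecreasing in $t$ and
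\begin{equation}\label{harnack}
R(y,t_1)\le R(x,t_2)\exp\frac{d_{t_1}(x,y)^2}{2(t_2-t_1)}\qquad(t_1<t_2).
\end{equation}
We scale so that $R\le1$. Constants $c,C>0$ may depend on the solution.

\subsection{The curvature radius and the reduced distance}

Put
\[
r(x,t)=\sup\{\rho:\ R\le\rho^{-2}\text{ on }B_t(x,\rho)\}\ \ge1 .
\]
This function is $1$-Lipschitz in $x$, nonincreasing in $t$, and continuous under smooth convergence. The Harnack estimate and Shi's estimates bound all derivatives of the curvature at the scale $r$.

Fix $x_0\in M$, and let $\ell(y,\tau)$ be the reduced distance from $(x_0,0)$ to $(y,-\tau)$. We use the following facts from \cite[\S7]{P} and \cite{Ye}, none of which requires noncollapsing:
\begin{equation}\label{ell}
|\nabla\ell|^2+R\le\frac{3\ell}\tau,\qquad
d_{-\tau}(y,z)^2\le C\tau\big(1+\ell(y,\tau)+\ell(z,\tau)\big),
\end{equation}
and $(\partial_\tau+\Delta)(4\tau\ell)\le6$ weakly. There is a point $x_\tau$ with $\ell(x_\tau,\tau)\le3/2$; we call any such point a \emph{center}. From \eqref{ell} and the definition of $\ell$,
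\begin{gather}
r(y,-\tau)^{-2}\le C\big(1+\ell(y,\tau)\big)/\tau,\label{rell}\\
\sqrt{\tau_2}\,\ell(y,\tau_2)\le\sqrt{\tau_1}\,\ell(y,\tau_1)+\frac12\int_{\tau_1}^{\tau_2}\sqrt\sigma\,R(y,-\sigma)\,d\sigma .\label{worldline}
\end{gather}
By \eqref{ell} and volume comparison, the reduced volume $\tilde V(\tau)$ is comparable to $\tau^{-3/2}\Vol\,B_{-\tau}(x_\tau,\sqrt\tau)$. If $\lim_{\tau\to\infty}\tilde V(\tau)>0$, the solution is noncollapsed \cite[\S7.3]{P}, \cite{Yo}. \emph{Until Section 6 we assume that $\tilde V(\tau)\to0$.}

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure based at $(x,t)$, at time $t-s$. The next lemma holds on any non-flat ancient solution with nonnegative curvature operator.

\begin{lemma}\label{lem:heat}
For every $p>0$, we have $\int r^{-p}\,d\nu_{x,t;s}\le C_p\big(r(x,t)^2+s\big)^{-p/2}$.
\end{lemma}

\begin{proof}
Base $\ell$ at $(x,t)$. Integrating the inequality for $4s\ell$ gives $\int\ell\,d\nu\le3/2$. The function $\sqrt\ell$ is $Cs^{-1/2}$-Lipschitz. By the Gaussian concentration of $\nu$ \cite{HN}, all moments of $\ell$ are bounded. So it suffices to show, with $\rho=r(x,t)$, that
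\[
r(y,t-s)^{-2}\le C\big(1+\ell(y,s)\big)^2/(\rho^2+s).
\]
For $s\ge\rho^2$ this follows from \eqref{rell}. For $s\le\rho^2$ we have $\ell(x,s)\le1$. If $d_{t-s}(x,y)\le\rho/2$, then $r(y,t-s)\ge\rho/2$. Otherwise \eqref{ell} gives $1/s\le C(1+\ell(y,s))/\rho^2$, and \eqref{rell} applies again.
\end{proof}

Define
\[
\mathcal O_\tau=\{y\in M:\ \ell(y,\tau)<5\log\tau\}.
\]
At time $-\tau$ this set has diameter at most $C\sqrt{\tau\log\tau}$, and $r^2\ge c\tau/\log\tau$ on it. Seen from a fixed later time, it is almost everything.

\begin{lemma}\label{lem:generic}
Let $B$ be a small convex ball in $(M,g(t))$. Then $B\cap\mathcal O_\tau$ has a connected component whose share of the $g(t)$-volume of $B$ tends to $1$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Put $U(y)=\int_{-\tau}^tR(y,t')\,dt'$. Then $dV_{-\tau}=e^UdV_t$, and $g(-\tau)\le e^Ug(t)$ because $2\Ric\le Rg$. By \eqref{worldline}, $\ell(\cdot,\tau)\le C+U/2$ on $B$. Since $U\le\tau$, \eqref{ell} shows that $B$ has diameter at most $C\tau$ at time $-\tau$. Its volume at that time is therefore at most $C\tau^3$.

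Let $\varphi=\min\{1,(\ell-4\log\tau)_+\}$. Where $\varphi\ne0$ we have $e^{-U/2}\le C\tau^{-4}$. Also $|d\varphi|_{g(-\tau)}\le C$ by \eqref{ell}. Hence
\[
\int_B\big(\varphi+|d\varphi|_{g(t)}\big)\,dV_t\le C\int_{B\cap\{\varphi\neq0\}}e^{-U/2}\,dV_{-\tau}\le C/\tau .
\]
Integrate $d\varphi$ along the segments joining pairs of points of $B$. Outside a set of pairs of measure $C/\tau$, we find $\varphi<1$ on the whole segment, which then lies in $\mathcal O_\tau$. The lemma follows from Fubini's theorem.
\end{proof}

\subsection{Short loops}

A \emph{loop} at $(x,t)$ is a vector $v\ne0$ with $\exp^{g(t)}_xv=x$. It has a length $l=|v|$ and an \emph{angle} $a\in[0,\pi]$, the rotation angle of its holonomy. As long as $l\ll r$, it continues uniquely to a loop when $x$ and $t$ vary. We call this \emph{sliding}. The first variation formula, the Jacobi equation and the evolution of the connection give
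\begin{equation}\label{slide}
\begin{gathered}
0\le-\partial_t\log l\le\tfrac12\max_{\text{loop}}R,\qquad|\partial_ta|\le Cl\,r^{-3},\\
|\nabla v|\le C(a+l/r),\qquad|\nabla a|\le Cl\,r^{-2}.
\end{gathered}
\end{equation}
The \emph{size} of $v$ at scale $\rho$ is $l/\rho+a$. Suppose $r\ge\rho/A$ along a path of length at most $A\rho$. By \eqref{slide}, sliding along it multiplies a small size by at most $C(A)$.

The injectivity radius of $g(0)$ is bounded below; for $M=\R^3$ see \cite{Sh}. Short loops persist forwards in time and do not get longer. Hence there is $\iota>0$ with
\[
\inj(M,g(t))\ge\iota\qquad\text{for all }t\le0 .
\]
In particular, Hamilton's compactness theorem \cite{H3} applies to any sequence of base points, without rescaling.

Fix an integer $N\ge1$. Let $c_j$ be the numbers such that $p'(0)=\sum_{j=0}^Nc_jp(j)$ for all polynomials $p$ of degree at most $N$. Let $v_j$ be the loop obtained by running $j$ times through $v$ and straightening. We define
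\[
X(v)=\sum_{j=1}^Nc_jv_j .
\]

\begin{lemma}\label{lem:log}
Suppose $r(x,t)\ge\rho$. Let $v$ be a continuous family of loops on $B_t(x,\rho)\times[t-\rho^2,t]$ with $|v|\le\varepsilon\rho$, where $\varepsilon\le\varepsilon(N)$. Then at $(x,t)$ the field $X=X(v)$ satisfies, for all $k\ge0$,
\begin{gather*}
|X-v|\le C\varepsilon|v|,\qquad|\nabla^kX|\le C\varepsilon\rho^{1-k},\\
|\nabla^k\mathcal L_Xg|+\rho|\nabla^k\partial_tX|\le C\varepsilon^{N+1}\rho^{-k},
\end{gather*}
where $C=C(N,k)$.
\end{lemma}

\begin{proof}
Scale so that $\rho=1$, and pull everything back by $\exp_x$ to a ball in $T_xM$. In linear coordinates the metrics have uniform $C^k$ bounds. The map $\phi(y)=\exp_yv(y)$ commutes with the projection to $M$. So it is independent of time and is an isometry of each metric. An isometry satisfies $\partial^2\phi=\Gamma\,\partial\phi-(\Gamma\circ\phi)\,\partial\phi\,\partial\phi$. Since $|\phi-\mathrm{id}|\le C\varepsilon$, interpolation and differentiation give $\phi-\mathrm{id}=O(\varepsilon)$ in every $C^k$ on a smaller ball. Therefore the $p$-th differences of the sequence $\phi^0,\dots,\phi^N$ are $O(\varepsilon^p)$ in every $C^k$.

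Let $\Phi_s$ be the polynomial in $s$ of degree at most $N$ with $\Phi_j=\phi^j$ for $0\le j\le N$. Newton's formula gives $\partial_s^p\Phi_s=O(\varepsilon^p)$ for $0\le s\le N$ and $p\geq1$. By the chain rule the same holds for $\Phi_s^*g$ and for $V_s(y)=\exp_y^{-1}\Phi_s(y)$.

The field $X'=\partial_s\Phi_s|_{s=0}$ is independent of time. As $\Phi_s^*g-g$ vanishes at $s=0,\dots,N$, its derivative $\mathcal L_{X'}g$ at $s=0$ is $O(\varepsilon^{N+1})$. As $V_j=v_j$ and $\partial_sV_s|_{s=0}=X'$, we also have $X=X'+O(\varepsilon^{N+1})$, together with all space and time derivatives. Finally, $v_j=jv+O(\varepsilon|v|)$ and $\sum jc_j=1$, which gives the first estimate.
\end{proof}

\subsection{Collapsed limits}

Consider rescaled flows $\lambda_j^{-2}g(t_j+\lambda_j^2t)$, $t\le0$, with base points $y_j$. We call this a \emph{collapsing sequence} if, at $t=0$, the curvature on $B(y_j,A)$ is bounded as $j\to\infty$ for each $A$, and $\Vol\,B(y_j,1)\to0$. We pass to subsequences freely, and write $Z$ for the pointed Gromov--Hausdorff limit at $t=0$.

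If $t_j=-\tau_j\to-\infty$, $\lambda_j^2=\tau_j$ and $\ell(y_j,\tau_j)$ is bounded, the sequence is collapsing, by \eqref{rell} and $\tilde V\to0$. We call it a \emph{blow-down}.

We state the theory of collapse with bounded curvature in the form it takes for our $M$. The topology of $M$ rules out Klein bottle fibres, mirror points, a circle as limit, and, by Gromov's theorem on almost flat manifolds \cite{BuK}, a point as limit.

\medskip
\noindent\textbf{Theorem} (Fukaya \cite{F1,F2}, Cheeger--Fukaya--Gromov \cite{CFG}). \textit{For every $A$ and large $j$, a domain containing $B(y_j,A)$ has one of the following structures.}
\begin{itemize}
\item[(1)] \textit{$Z$ is a two-dimensional Riemannian orbifold with isolated cone points, and the domain is Seifert fibred over an open subset of $Z$. Loops whose size tends to zero are powers of the regular fibre.}
\item[(2)] \textit{$Z$ is an interval, possibly unbounded. Over its interior the domain is fibred by tori, whose fundamental groups are generated by loops of size tending to zero. Over a neighbourhood of an end point it is a solid torus around a core circle.}
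\end{itemize}
\textit{The diameters of the fibres and cores tend to zero. The fibre or core over a given point of $Z$ has a tubular neighbourhood of definite radius, whose universal cover has bounded geometry.}

\begin{proposition}\label{prop:thin}
Suppose $Z$ is noncompact. Then there are domains $\Omega_j\supset B(y_j,A_j)$, $A_j\to\infty$, each a solid torus or $T^2\times I$, whose universal covers converge smoothly to a complete ancient solution $N$. This solution is flat or is $\R\times\mathrm{cigar}$. In the second case $\Omega_j$ is a solid torus and $Z$ is a quotient of the cigar.
\end{proposition}

\begin{proof}
In case (2) the assertion about $\Omega_j$ is clear. In case (1), $Z$ is noncompact and nonnegatively curved. It cannot be nonorientable or have two cone points of order two, since then $M$ would contain a Klein bottle. So it is a cylinder or a plane with at most one cone point, and the assertion holds again.

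In each case the tubular neighbourhood of a suitable fibre or core is $\pi_1$-injective in $\Omega_j$. Hence the universal covers do not collapse. They converge to a complete solution $N$, and the deck groups converge to a closed noncompact abelian group $G$ with $N/G=Z$. A nonnegatively curved manifold without lines has compact isometry group \cite{CG}. So $N=\R\times\Sigma$, where $\Sigma$ is a flow on a surface with $\partial_tR\ge0$.

Suppose $\Sigma$ is not flat. Then $G$ acts cocompactly on $\R$, so $\Sigma$ is noncompact. Its curvature is bounded. Otherwise point-picking at infinity would give a non-flat limit surface containing a line; this limit does not collapse, because unit balls in $\Sigma$ have area bounded below \cite{CK}. Thus $\Sigma$ is the cigar \cite{Chu,DS}. The group $G$ preserves the axis and its orbits have positive dimension. It therefore acts transitively on the axis, and the last statement follows.
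\end{proof}

Two consequences will be used often. First, loops of length tending to zero, at bounded distance from $y_j$, are essential in $\Omega_j$. Second, $\pi_1(\Omega_j)$ is abelian, so a loop determines a deck transformation. Hence the result of sliding a loop of small size over a bounded region does not depend on the path.

\begin{lemma}\label{lem:rate}
There is $\beta>0$ such that $\tilde V(\tau)\le\tau^{-\beta}$ for large $\tau$.
\end{lemma}

\begin{proof}
Otherwise $\tilde V(2\tau_j)/\tilde V(\tau_j)\to1$ for some $\tau_j\to\infty$. Take the blow-down at centers. With $u=(4\pi\tau)^{-3/2}e^{-\ell}$, the distribution $-(\partial_\tau-\Delta+R)u$ is a nonnegative measure. Its mass over $[\tau_j,2\tau_j]$ is $\tilde V(\tau_j)-\tilde V(2\tau_j)=o(\tilde V(\tau_j))$.

Pull this measure back by the exponential map at a point at bounded rescaled distance from the center. On a small ball the multiplicity of this map is $O(1/\tilde V(\tau_j))$, so the mass of the pullback tends to zero. As in \cite[\S11.2]{P}, the limit of $\ell$ on these local covers is then smooth and satisfies
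\[
\Ric+\nabla^2\ell=\frac g{2\tau}.
\]

Suppose $Z$ is noncompact. The cigar is not a shrinking soliton, so $N$ is flat. Then $\ell$ has a unique minimum on $N$, which is fixed by $G$. This is impossible, since $G$ is noncompact.

Suppose $Z$ is compact. At a maximum of $\ell$ the Ricci tensor is positive. By the strong maximum principle \cite{H1}, the sectional curvature of the limit is positive everywhere. So the rescaled metrics on $\mathbb S^3$ are uniformly positively pinched. By the theorem of Burago and Toponogov \cite{BT} they cannot collapse, a contradiction.
\end{proof}

\section{Solutions of small diameter}

In this section the whole manifold is collapsed along a sequence of times, and the rate in Lemma \ref{lem:rate} suffices to produce a symmetry.

We recall from \cite{B2} that if $\partial_tY=\Delta Y+\Ric(Y)$, then $|Y|$ is a subsolution of the heat equation and $h=\mathcal L_Yg$ solves $\partial_th=\Delta_Lh$. Also $\Delta Y+\Ric(Y)=\operatorname{div}h-\frac12\nabla\operatorname{tr}h$ for any vector field $Y$.

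\begin{theorem}\label{thm:small}
If $\liminf_{\tau\to\infty}\diam(M,g(-\tau))/\sqrt\tau<\infty$, then an effective circle action preserves all the metrics $g(t)$.
\end{theorem}

\begin{proof}
Let $\tau=\tau_j\to\infty$ realize the bound. Then $r\ge c\sqrt\tau$ on all of $M$. By Lemma \ref{lem:rate}, the injectivity radius at the center is at most $C\tau^{1/2-\beta/3}$. Dirichlet's box principle, applied to the angles of the powers of a shortest loop, gives a loop $v$ of size at most $C\tau^{-\beta/6}$ at scale $\sqrt\tau$.

Slide $v$ along minimizing geodesics; its size grows by a bounded factor. The result does not depend on the geodesic. In case (1), $v$ is a power of the regular fibre, and the fibres can be oriented because $M$ is simply connected. In case (2), $M$ is the union of two solid tori overlapping in $T^2\times I$, and all three pieces have abelian fundamental group. So $v$ is a continuous family on $M$. By Lemma \ref{lem:log} with $N$ large, the field $X=X(v)$ satisfies, at time $-\tau$,
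\[
|X|\ge\iota,\qquad|\mathcal L_Xg|+|\nabla\mathcal L_Xg|\le\tau^{-11}.
\]

Solve $\partial_tY=\Delta Y+\Ric(Y)$ with $Y(-\tau)=X$, and put $h=\mathcal L_Yg$. The tensor $\eta=g+2(t+\tau)\Ric$ also solves the Lichnerowicz equation. This equation preserves nonnegativity, because the sectional curvature is nonnegative. Hence $-\tau^{-11}\eta\le h\le\tau^{-11}\eta$. By derivative estimates, $|h|+|\nabla h|\le C\tau^{-10}$ on $[-\tau,0]$. Thus $|\partial_tY|\le C\tau^{-10}$. Since $g(0)\le g(t)$, we get $|Y(t)-X|_{g(0)}\le C\tau^{-9}$.

Let $U=\int_{-\tau}^0R\,dt$. Then $\int e^UdV_0=\Vol(M,g(-\tau))\le C\tau^{3/2}$, so $e^U\le C\tau^{3/2}$ at some point. There $|X|_{g(0)}\ge e^{-U/2}\iota\ge c\tau^{-3/4}$.

Divide $Y$ by $\sup|X|_{g(0)}$. As $\nabla^2Y$ is controlled by $Y$ and $\nabla h$, a subsequence converges in $C^1$ on compact time intervals. The limit is a nonzero time-independent field which is Killing for every $g(t)$. The common isometry group of these metrics is compact and has positive dimension, so it contains a circle.
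\end{proof}

\section{The circumference of solutions of large diameter}

Throughout this section we assume that
\begin{equation}\label{large}
\diam(M,g(-\tau))/\sqrt\tau\to\infty,
\end{equation}
which includes the case $M=\R^3$. Then Proposition \ref{prop:thin} applies to every blow-down.

\medskip
\noindent\textbf{Definition.} The solution has \emph{finite circumference} if, for some $K$ and $L$, there is a continuous family of loops of length at most $L$ on the space-time region $\{r>K\}$.

\begin{theorem}\label{thm:circ}
Under \eqref{large} the solution has finite circumference. Moreover, one of the following holds.
\begin{itemize}
\item[(a)] There are points $(y_j,t_j)$, $t_j\to-\infty$, at which $\inj\ge cR^{-1/2}$.
\item[(b)] There are two families of loops as in the definition, and a point $x$ with $r(x,t)\to\infty$ at which they stay uniformly linearly independent as $t\to-\infty$.
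\end{itemize}
\end{theorem}

The proof fills the rest of the section. Sizes at time $-\sigma$ are measured at scale $\sqrt\sigma$ unless another scale is named.

\subsection{The blow-downs are flat}

\begin{lemma}\label{lem:phase}
Suppose that $x$ is a center at time $-\sigma_1$, and that $\sigma R(x,-\sigma)\le1/10$ for $\sigma\in[\sigma_1,\sigma_2]$. Then $\ell(x,\sigma)\le2$ on this interval. A loop at $(x,-\sigma_1)$ of sufficiently small size $\varepsilon$ continues over the interval with size at most $C\varepsilon$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{worldline}. It gives $r(x,-\sigma)\ge c\sqrt\sigma$, so $R\le1/(2\sigma)$ along a loop of small size. By \eqref{slide}, $l(\sigma)\le l(\sigma_1)(\sigma/\sigma_1)^{1/4}$. The angle then changes by at most $C\int l\sigma^{-3/2}d\sigma\le C\varepsilon$.
\end{proof}

We say that loops $m,n$ at $(x,-\sigma)$ \emph{span a neck} if there is $y\in B_{-\sigma}(x,\sqrt\sigma)$ such that $B_{-\sigma}(y,\sqrt\sigma/10)$ lies in an open set $U\cong T^2\times\R$, and $m,n$, slid to $y$, generate $\pi_1(U)$. A neck gives an embedded torus $T^2\times\{0\}$ with two marked classes.

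\begin{lemma}\label{lem:neck}
There are $\varepsilon_0$ and $\sigma_0$ with the following property. Let $\sigma_1\ge\sigma_0$ and $\ell(x,\sigma)\le2$ on $[\sigma_1,\sigma_2]$. Let $m,n$ be loops at $x$ of size at most $\varepsilon_0$ on this interval, which span a neck at $\sigma_1$. Then they span necks on the whole interval, and the marked tori can be chosen isotopic in $M$.
\end{lemma}

\begin{proof}
By iteration we may assume $\sigma_2\le2\sigma_1$. Consider a sequence of such situations with $\sigma_1\to\infty$ and sizes tending to zero, and blow down at $(x,-\sigma_1)$. If $Z$ were two-dimensional, then $m$ and $n$ would be powers of the fibre inside $B(y,1/10)$, and would generate a cyclic subgroup of $\pi_1(U)$. The same would happen, with the core in place of the fibre, if $y$ converged to an end point of $Z$.

So $Z$ is an interval and $y$ converges to an interior point. The fibre through $y$ lies in $U$ and carries $\pi_1(U)$, so it is isotopic to $T^2\times\{0\}$. On bounded sets the metrics at the times $-\sigma$, $\sigma\in[\sigma_1,2\sigma_1]$, are uniformly equivalent. So the same fibration provides the necks at these times.
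\end{proof}

\begin{lemma}\label{lem:flat}
There is a point $x$ such that $\ell(x,\sigma)\le2$ for large $\sigma$, and $\sigma R(x,-\sigma)\to0$.
\end{lemma}

\begin{proof}
We claim that $\tau R(x_\tau,-\tau)\to0$ for every choice of centers. Granting this, \eqref{harnack} and \eqref{ell} show that $\sigma R(\cdot,-\sigma)\to0$ uniformly on $\{\ell\le2\}$. By Lemma \ref{lem:phase} and continuity, a center at a sufficiently early time is the required point.

Suppose the claim fails along $\tau_j\to\infty$. By \eqref{harnack}, \eqref{ell} and Lemma \ref{lem:phase}, there is $\delta\in(0,1/10)$ such that no center $x$, at any time $-\sigma_1$, satisfies $\sigma R(x,-\sigma)<\delta$ for all $\sigma\ge\sigma_1$. We derive a contradiction in three steps. Each step produces a solid torus.

\emph{Step 1.} The blow-down at $\tau_j$ is $\R\times\mathrm{cigar}$. Let $\sigma_j=\Lambda_j\tau_j$, where $\Lambda_j\to\infty$ slowly, and let $x_j$ be a center at time $-\sigma_j$. The curvature at the tip of the cigar is constant in time, while $r(x_j,-\sigma_j)\ge c\sqrt{\sigma_j}$. So $x_j$ lies far out on the cigar, and $\sigma_jR(x_j,-\sigma_j)\to0$. The circumference of the cigar is $o(\sqrt{\sigma_j})$. Hence there are loops $m,n$ at $x_j$, of size tending to zero, which span a neck. Its torus bounds a solid torus $V$, and we may take $m$ to be the meridian of $V$.

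\emph{Step 2.} Let $\sigma_j'>\sigma_j$ be the first value with $\sigma R(x_j,-\sigma)=\delta$. By Lemmas \ref{lem:phase} and \ref{lem:neck}, at time $-\sigma_j'$ the loops $m,n$ still have size tending to zero and span an isotopic neck. The blow-down at $(x_j,-\sigma'_j)$ is not flat, so it is again $\R\times\mathrm{cigar}$. Thus the torus of the neck bounds a solid torus $V'$ in which the short loop $m$ is essential. Since $m$ is null-homotopic on the side corresponding to $V$, the solid torus $V'$ is the other side. So $M=\mathbb S^3$, and $m$ and the meridian $m'$ of $V'$ generate the fundamental group of the torus.

\emph{Step 3.} Repeat Step 1 starting from $\sigma_j'$. If the new factor $\Lambda_j$ grows slowly enough, the size of $m$, slid to the new center, still tends to zero. So does the size of $m'$, and the two span a neck. Now repeat Step 2. We find that the torus bounds a solid torus in which both $m$ and $m'$ are essential. But on each side of the torus one of them is null-homotopic. This is a contradiction.
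\end{proof}

We fix this point $x$, chosen as a center at a sufficiently early time. All blow-downs at $x$ are flat, by the strong maximum principle. Hence
\[
H(\sigma):=r(x,-\sigma)\qquad\text{satisfies}\qquad H(\sigma)/\sqrt\sigma\to\infty .
\]
At early times there are loops at $x$ with $l/\sqrt\sigma$ arbitrarily small. By \eqref{slide}, such a loop continues to all earlier times, its angle has a limit $a_\infty$, and
\begin{equation}\label{subpoly}
l(\sigma)\le\sigma^{o(1)},\qquad|a(\sigma)-a_\infty|\le\sigma^{-1/2+o(1)} .
\end{equation}
We call these loops \emph{persistent}.

\subsection{Growth of the curvature radius}

\begin{lemma}\label{lem:H}
Every persistent loop has $a_\infty=0$, and $H(\sigma)\ge\sigma^{4/7}$ for large $\sigma$.
\end{lemma}

\begin{proof}
We first locate the curvature that limits the size of $H$.

\begin{sublemma}\label{sub:points}
Let $\sigma_j\to\infty$ and $H_j=H(\sigma_j)$, and work at time $-\sigma_j$.
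\begin{itemize}
\item[(i)] After rescaling by $H_j$, the ball $B(x,\frac9{10}H_j)$ is asymptotically isometric to the corresponding ball in a blow-down at $x$.
\item[(ii)] There are points $y_j$ with $H_j\le d(x,y_j)\le3H_j$ such that $Q_j=R(y_j)$ satisfies $Q_jH_j^2\to\infty$, and $R\le4Q_j$ on $B(y_j,A_jQ_j^{-1/2})$ with $A_j\to\infty$.
\end{itemize}
\end{sublemma}

\begin{proof}
Rescale by $H_j$, shifting $-\sigma_j$ to time $0$. Suppose the curvature is bounded on $B(x,b)$ along a subsequence. By the Harnack estimate it is bounded there at all earlier times, and we obtain limits on local covers. For each rescaled time $t<0$, Lemma \ref{lem:flat} shows that the limit has $R(x,t)=0$. By the strong maximum principle and continuity, the limit is flat on $B(x,b)$ for all $t\le0$.

We can take $b=1$. So on $B(x,9/10)$ the metrics at the rescaled times $0$ and $-1$ are asymptotically equal. The latter is a blow-down, since $\sigma_j=o(H_j^2)$. This proves (i). We cannot take $b=2$, since then $r(x,-\sigma_j)>H_j$ for large $j$. So the curvature on $B(x,2)$ tends to infinity, and point-picking gives (ii).
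\end{proof}

\emph{The angles.} Suppose that a persistent loop has $a_\infty\ne0$. In every blow-down at $x$ it converges to a nontrivial rotation of the flat manifold $N$ fixing the base point. This cannot happen if $\Omega_j=T^2\times I$, for then $G$ acts freely. So $\Omega_j$ is a solid torus whose core converges to the axis of the rotation. A generator $\gamma$ of $\pi_1(\Omega_j)$ is thus a persistent loop at $x$. The domains at nearby times overlap, so $\gamma$ remains a generator and the given loop remains a fixed power of it. Hence $\gamma$ has a limiting angle $a_0\ne0$.

Apply Sublemma \ref{sub:points} and rescale by $H_j$. Let $V$ be the solid torus of radius $1/10$ about the core, and let $W=M\setminus V$. Then $H_1(W)=\mathbb Z$ is generated by the meridian $\mu$ of $V$. Let $\tilde W$ be the infinite cyclic cover.

The shell between the radii $1/4$ and $3/4$ is $T^2\times I$. Its preimage in $\tilde W$ has fundamental group generated by a longitude $\gamma\mu^k$. On the universal cover of the shell, this element turns around the axis by an angle of at least $a_0-o(1)$. So the injectivity radius of $\tilde W$ is bounded below at the points above radius $1/2$.

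Apply volume comparison in $\tilde W$ to a chain of balls along a minimizing geodesic from such a point to $y_j$. It shows that the balls of radius $1/10$ about a lift of $y_j$ have volume bounded below. Now rescale $\tilde W$ at this lift so that the scalar curvature there is $1$. The limit is a non-flat ancient solution with bounded nonnegative curvature operator and positive asymptotic volume ratio. This contradicts \cite[\S11.4]{P}. Hence $a_\infty=0$.

\emph{The radius.} Let $\sigma=\sigma_j\to\infty$ be any sequence, and take $H=H_j$, $y_j$ and $Q=Q_j$ from the sublemma. By \eqref{ell} and volume comparison,
\begin{equation}\label{QH}
Q\le\frac{CH^2}{\sigma^2},\qquad
\Vol\,B(y_j,Q^{-1/2})\le C\Big(\frac H{\sqrt\sigma}\Big)^3\Vol\,B(x,\sqrt\sigma).
\end{equation}
At the scale $Q^{-1/2}$, after passing to a subsequence, either there is no collapse at $y_j$, or by Proposition \ref{prop:thin} the covers converge to $\R\times\mathrm{cigar}$. We distinguish two cases.

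\emph{Case (a): no blow-down at $x$ is one-dimensional.} By (i), the Gromov--Hausdorff limit at scale $H$ is two-dimensional. By Toponogov's theorem, every ball about $y_j$ of radius $\rho\le H$ then contains at least $c\varepsilon^{-2}$ points that are $\varepsilon\rho$-separated, for each fixed $\varepsilon$ and large $j$. Large balls in a quotient of the cigar do not have this property. So there is no collapse at $y_j$:
\begin{equation}\label{thick}
\inj(y_j)\ge cQ^{-1/2}.
\end{equation}
By \eqref{subpoly}, a persistent loop has $\sigma^{1/2-o(1)}$ distinct powers of length less than $c\sqrt\sigma$. Hence $\Vol\,B(x,\sqrt\sigma)\le\sigma^{1+o(1)}$. Now \eqref{QH} gives $c\sigma^3H^{-3}\le H^3\sigma^{-1/2+o(1)}$, that is, $H\ge\sigma^{7/12-o(1)}$.

\emph{Case (b): some blow-down at $x$ is one-dimensional.} Then at some early time two loops $m,n$ at $x$, of arbitrarily small size, span a neck. By Lemmas \ref{lem:phase} and \ref{lem:neck}, they do so at all earlier times. By \eqref{subpoly} and $a_\infty=0$, their sizes are at most $\sigma^{-1/2+o(1)}$. The products $m^pn^q$ with $|p|,|q|\le\sigma^{1/2-o(1)}$ are distinct in the neck. Counting them and using volume comparison, we get $\Vol\,B(x,\sqrt\sigma)\le\sigma^{1/2+o(1)}$.

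On the other hand, $\Vol\,B(y_j,CQ^{-1/2})\ge cQ^{-1}$. This is clear if there is no collapse at $y_j$, since $Q\le1$. In the cigar case it follows from the tubular neighbourhood of the core, which has radius at least $cQ^{-1/2}$. Indeed the core is essential in that neighbourhood, so its length is at least $2\iota$. Now \eqref{QH} and volume comparison give $c\sigma^2H^{-2}\le H^3\sigma^{-1+o(1)}$, that is, $H\ge\sigma^{3/5-o(1)}$.

Both exponents exceed $4/7$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:circ}}

Let $v$ be a persistent loop. By Lemma \ref{lem:H} and \eqref{slide}, its length is bounded and its angle is $O(\sigma^{-5/7})$.

The set $\mathcal O_\sigma$ lies in $B_{-\sigma}(x,\rho)$, where $\rho=C\sqrt{\sigma\log\sigma}=o(H)$. At scale $\rho$ the size of $v$ is $O(1/\rho)$. Rescaling by $\rho$ gives a collapsing sequence with curvature tending to zero. Its limit is noncompact, because $M$ is not almost flat. By Proposition \ref{prop:thin} and the remarks after it, there are $\sigma_j\to\infty$ and $L$ such that, at time $-\sigma_j$, the loop $v$ slides to a continuous family $v^j$ of length at most $L$ on $\mathcal O_{\sigma_j}$.

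It remains to pass to the whole region $\{r>K\}$, where $K\gg L$. If $y\in\mathcal O_{\sigma_j}$, $t>-\sigma_j$ and $r(y,t)>K$, then $v^j(y)$ continues forwards to a loop $v^j(y,t)$ of length at most $L$.

Cover $\{r>K\}$ by countably many cylinders $B\times I$ contained in it, where $B$ is a small convex ball. Choose them so small that any loop of length at most $L$, at any point of a cylinder, slides over that cylinder with length at most $2L$. On each cylinder there are only finitely many such families, and two of them that agree at one point coincide.

Let $B_j$ be the large component of $B\cap\mathcal O_{\sigma_j}$ given by Lemma \ref{lem:generic}. On $B_j\times I$, the family $v^j$ coincides with one of these finitely many families. After passing to a diagonal subsequence, this choice is eventually independent of $j$ for every cylinder. The choices agree on overlaps, since the sets $B_j$ fill up $B$ in measure. They define a continuous family of loops of length at most $L$ on $\{r>K\}$. So the circumference is finite.

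By Lemma \ref{lem:H}, a small neighbourhood of $x$ stays within bounded distance of $x$ as $\sigma\to\infty$. It therefore lies in $\mathcal O_\sigma$, and at $x$ our family is the original loop $v$.

In Case (a) of Lemma \ref{lem:H}, conclusion (a) is \eqref{thick}. In Case (b), apply the construction to $m$ and to $n$. Suppose their limits at $x$, along some sequence of times, were linearly dependent. Then some fixed nontrivial product $m^pn^q$ would have length less than $\iota$. It is essential in the neck, so this is impossible. This proves (b). \ \rule{0.5em}{0.5em}

\section{The Killing field}

In this section we turn a family of bounded loops into an isometric circle action. The main tool is a Liouville theorem for the Lichnerowicz equation.

\subsection{A Liouville theorem}

By a \emph{backward limit} we mean a limit, without rescaling, at points $(y_j,t_j)$ with $t_j\to-\infty$. It is an eternal solution.

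\begin{proposition}\label{prop:liouville}
Let $\partial_th=\Delta_Lh$ on $M\times(-\infty,0]$, with $|h|\le Cr^{-3}$. Suppose that $h$ converges to zero along every backward limit which is covered by $\R\times\mathrm{cigar}$. Then $h=0$.
\end{proposition}

\begin{proof}
Put
\[
P=\frac{2|\Ric|^2}R,\qquad V=R-P,\qquad
\mathcal H(y,t)=\int_0^\infty\!\!\int|h|\,d\nu_{y,t;s}\,ds .
\]
We have $V\ge0$, with equality only where the eigenvalues of $\Ric$ are $0,R/2,R/2$. By Lemma \ref{lem:heat}, $\mathcal H\le C/r$.

\begin{sublemma}\label{sub:H}
For every $\varepsilon>0$ there is $\eta>0$ such that $\mathcal H(y,t)\le\varepsilon$ whenever $t\le-1/\eta$ and $V(y,t)\le\eta$.
\end{sublemma}

\begin{proof}
Take a backward limit along points where $V\to0$. If it is flat, then $r\to\infty$ and $\mathcal H\to0$. Otherwise $\Ric$ has a null vector, so the universal cover is the product of a line and a non-flat eternal surface. This surface is the cigar \cite{Chu,DS}. Hence $h\to0$ locally uniformly. For fixed $s$, the measures $\nu_{y,t;s}$ have uniformly bounded second moment about $y$, by the proof of Lemma \ref{lem:heat}. So the inner integral in $\mathcal H$ tends to zero. It is at most $C(1+s)^{-3/2}$, and dominated convergence gives $\mathcal H\to0$.
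\end{proof}

We have $(\partial_t-\Delta)R=PR$. The estimate of Anderson and Chow \cite{AC} says that $(\partial_t-\Delta)|h|\le P|h|$. Fix $t_0$, put $\tau=t_0-t$, and solve the adjoint equation
\[
\partial_\tau k=\Delta k-Vk,
\]
with smooth, compactly supported initial value $0\le k_0\le1$, $k_0\not\equiv0$. Then $0\le k\le1$.

Let $d$ be the distance from a fixed point. We have $\partial_\tau d\le C$ \cite{H3}, and $\Delta\sqrt{1+d^2}\le C$ weakly. It follows that
\begin{equation}\label{tail}
\int ke^{d}\,dV_t\le Ce^{C\tau},
\end{equation}
which also justifies the integrations by parts below. The measures $m_\tau=kR\,dV_t$ have constant mass $m_0$, and $\int k|h|\,dV_t$ is nondecreasing in $\tau$. Let $I$ be its value at $\tau=0$.

The function $k$ solves the conjugate heat equation with the source $Pk\le Rk$. Apply Duhamel's formula to $\int k|h|\,dV_t$ and integrate over $0\le\tau\le T$. This gives
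\begin{equation}\label{TI}
TI\le C+\int_0^T\!\!\int\mathcal H\,dm_\tau\,d\tau .
\end{equation}

Next we show that $m_\tau$ spends little time in the set $\{V\ge\eta\}$. For $\lambda>0$, the function $\psi=\lambda k/(k+\lambda)$ is concave in $k$. Therefore
\[
(\partial_\tau-\Delta+V)\psi\ge V\,\frac{\lambda k^2}{(k+\lambda)^2}.
\]
Multiply by $R$ and integrate. Since $0\le\int\psi R\,dV_t\le m_0$, we obtain
\[
\int_0^T\!\!\int V\,\frac{\lambda k^2}{(k+\lambda)^2}\,R\,dV_t\,d\tau\le m_0 .
\]
Integrate this against $d\lambda/\lambda$ over $[T^{-7},1]$, and use
\[
\int_{T^{-7}}^1\frac{k^2\,d\lambda}{(k+\lambda)^2}
=\frac{k^2}{k+T^{-7}}-\frac{k^2}{k+1}\ge\frac k2-T^{-7}.
\]
The ball $\{d\le T^2\}$ has volume at most $CT^6$. By \eqref{tail}, the mass of $m_\tau$ outside it is at most $Ce^{CT-T^2}$. Hence
\[
\int_0^Tm_\tau\{V\ge\eta\}\,d\tau\le C(\eta)\log T .
\]
Insert this and Sublemma \ref{sub:H} into \eqref{TI}, divide by $T$, and let $T\to\infty$. We get $I\le\varepsilon m_0$ for every $\varepsilon>0$. So $I=0$. As $k_0$ and $t_0$ are arbitrary, $h=0$.
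\end{proof}

\subsection{Construction of the action}

\begin{theorem}\label{thm:killing}
Let $v$ be a continuous family of loops of length at most $L$ on $\{r>K\}$. Then there is a bounded time-independent vector field $Y\ne0$ which is Killing for every $g(t)$ and whose time-one flow is the identity. It satisfies $|\nabla Y|\le C/r$ everywhere, and $|Y-v|\le C/r$ on $\{r>K\}$. The fields obtained from two such families commute.
\end{theorem}

\begin{proof}
We may enlarge $K$. Apply Lemma \ref{lem:log} with $N=4$ and $\rho=r/2$ on $\{r>2K\}$. By the compactness theorem, $\min\{r,4K\}$ is uniformly continuous on space-time. So there is a cutoff function $\chi$ with bounded derivatives which vanishes on $\{r\le2K\}$ and equals $1$ on $\{r\ge3K\}$. Put $X=\chi X(v)$ and $F=\partial_tX-\Delta X-\Ric(X)$. Then
\[
|\mathcal L_Xg|\le Cr^{-5},\qquad|F|+r|\nabla F|\le Cr^{-6}.
\]
Solve $\partial_tE-\Delta E-\Ric(E)=-F$ with zero data at time $-T$. Since $(\partial_t-\Delta)|E|\le|F|$, Lemma \ref{lem:heat} gives
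\[
|E|\le C\int_0^\infty(r^2+s)^{-3}ds\le Cr^{-4}.
\]
We let $T\to\infty$ and keep the name $E$ for a limit. Interior estimates on local covers give $|\nabla E|\le Cr^{-5}$.

The field $Y=X+E$ is bounded and solves $\partial_tY=\Delta Y+\Ric(Y)$. It satisfies the two estimates in the statement. The tensor $h=\mathcal L_Yg$ solves the Lichnerowicz equation, and $|h|\le Cr^{-5}$.

We check the remaining hypothesis of Proposition \ref{prop:liouville}. Take a backward limit covered by $\R\times\mathrm{cigar}$, and lift the limits $Y_\infty$ and $v_\infty$ to the cover. For large $K'$ the region $\{r>K'\}$ there is connected. On it, $y\mapsto\exp_yv_\infty(y)$ is one fixed deck transformation. This map preserves orientation and has bounded displacement, so it is a translation of $\R$ times a rotation of the cigar.

Consequently the geodesics $v_\infty$ are homotopic, in the end of the cigar, to the time-one orbits of a single Killing field $W=b\,\partial_z+b'\partial_\theta$. The cigar is asymptotically cylindrical, so $|W-v_\infty|\to0$ as $r\to\infty$. Thus $|Y_\infty-W|$ is a bounded subsolution of the heat equation which tends to zero as $r\to\infty$. By Lemma \ref{lem:heat},
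\[
|Y_\infty-W|(y,t)\le\int|Y_\infty-W|\,d\nu_{y,t;s}\to0\qquad(s\to\infty).
\]
So $Y_\infty=W$ is a Killing field, as required.

Proposition \ref{prop:liouville} gives $h=0$, and then $\partial_tY=0$. We have $Y\ne0$ because $|v|\ge2\iota$. Where $r$ is large, the orbit of $Y$ through $y$ follows the geodesic $v(y,t)$ up to an error $C/r$. Hence the time-one map $\phi$ of $Y$ satisfies
\[
d_0(y,\phi y)\le d_t(y,\phi y)\le C/r(y,t).
\]
By Lemma \ref{lem:generic}, every ball contains points at which $r(\cdot,t)$ is arbitrarily large for some $t$. So $\phi=\mathrm{id}$. For two such fields we have $|[Y,Y']|_{g(0)}\le C/r(\cdot,t)$, and the bracket vanishes for the same reason.
\end{proof}

\section{The main theorem and a bound for $R_{\max}$}

We now drop the standing assumptions of Section 2.

\begin{theorem}\label{thm:main}
Let $(M^3,g(t))$ be a simply connected ancient solution. Then an effective circle action preserves all the metrics $g(t)$. If the sectional curvature is positive, then at least one of the following holds.
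\begin{itemize}
\item[(i)] The solution is noncollapsed.
\item[(ii)] $M=\mathbb S^3$ and $\liminf_{t\to-\infty}\diam(M,g(t))/\sqrt{|t|}<\infty$.
\item[(iii)] The solution has finite circumference, the orbits of the action have length bounded uniformly in space and time, and
\[
\lim_{t\to-\infty}R_{\max}(t)>0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
As noted in Section 2, we may assume that the sectional curvature is positive. If $\tilde V$ has a positive limit, we are in case (i), and the solution is rotationally symmetric by \cite{B2,BK,BDS}.

Suppose $\tilde V\to0$. If (ii) holds, Theorem \ref{thm:small} gives the action. Otherwise \eqref{large} holds, and Theorems \ref{thm:circ} and \ref{thm:killing} give finite circumference and a circle action with bounded orbits. We divide by its finite kernel to make it effective.

It remains to bound $R_{\max}$, which is nondecreasing. Consider alternative (a) of Theorem \ref{thm:circ}. At $(y_j,t_j)$, either $r\le K$, or $cR^{-1/2}\le\inj\le L/2$. In both cases $R_{\max}(t_j)\ge c'>0$.

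In alternative (b), Theorem \ref{thm:killing} gives two commuting, linearly independent periodic Killing fields $Y,Y'$. They generate an action of $T^2$. Such an action on $\mathbb S^3$ or $\R^3$ is never locally free. So some nonzero integer combination $Y''$ of $Y$ and $Y'$ vanishes at a point $z$. Its time-one flow is the identity, and hence $|\nabla Y''|(z,t)\ge2\pi$ for all $t$. But $|\nabla Y''|\le C/r$. Therefore $r(z,t)$ is bounded, and $R_{\max}(t)\ge c>0$.
\end{proof}

\noindent\textbf{Remark.} For an arbitrary three-dimensional ancient solution, the theorem applies to the universal cover. In alternative (b) the proof gives an isometric action of $T^2$, of cohomogeneity one. We do not classify the symmetric solutions, and we do not prove that the solutions in (ii) are of Type I. For steady solitons, Lai \cite{L2} obtains in addition a reflection symmetry; no reflection is claimed here.

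\end{document}
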